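\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}

\begin{document}

\title[Totally geodesic restriction estimates]
{Totally geodesic restriction estimates for eigenfunctions on flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on a flat torus of any dimension, the restriction of an $L^2$-normalized eigenfunction of frequency $\la$ to a unit piece of any hyperplane has $L^2$-norm bounded by a power of $\log\la$. Up to this factor, this is the restriction conjecture of Bourgain and Rudnick for hyperplanes. In three or more dimensions the earlier bounds lost a power of $\la$. We also prove the conjecture of Huang and Zhang for totally geodesic submanifolds of codimension $m\ge4$, and for $m\ge5$ we obtain the optimal bound $O(\la^{m/2-1})$ with no loss. For geodesics in flat $3$-manifolds, where Chen and Sogge proved the bound $o(\la^{1/2})$, we get $O(\la^{1/4}\log\la)$. The proofs use a determinant argument for lattice points on a sphere which are close to a line, and averages over expanding horocycles in the space of lattices.
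\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how large an eigenfunction of a compact flat manifold can be on a totally geodesic submanifold. We find the correct power of the frequency in every dimension, and in every codimension other than two and three. In those two codimensions we improve the known bounds. All the estimates are uniform in the position and direction of the submanifold.

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$, and let
$$-\Delta_g e_\la=\la^2e_\la,\qquad \la\ge3.$$
If $\Sigma$ is a submanifold of codimension $m$, Burq, G\'erard and Tzvetkov~\cite{BGT} and Hu~\cite{Hu} proved that
\begin{equation}\label{1.1}
\|e_\la\|_{L^2(\Sigma)}\le C\|e_\la\|_{L^2(M)}\times
\begin{cases}
\la^{\frac14},& m=1,\\
\la^{\frac12}(\log\la)^{\frac12},& m=2,\\
\la^{\frac{m-1}2},& m\ge3.
\end{cases}
\end{equation}
The powers of $\la$ are attained on round spheres. For geodesics in three dimensions, Chen and Sogge~\cite{CS} removed the logarithm, and they obtained $o(\la^{1/2})$ when the curvature is constant and nonpositive. Blair~\cite{Bl} and Zhang~\cite{Zh} later found logarithmic gains in constant curvature.

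When the curvature is zero much more is expected. For the square torus, Bourgain and Rudnick~\cite[Conjecture 1.9]{BR} conjectured that every real analytic hypersurface satisfies
\begin{equation}\label{1.2}
\|e_\la\|_{L^2(\Sigma)}\le C\|e_\la\|_{L^2(M)},\qquad m=1,
\end{equation}
and Huang and Zhang~\cite{HZ} conjectured that
\begin{equation}\label{1.3}
\|e_\la\|_{L^2(\Sigma)}\le C_\e\la^{\frac m2-1+\e}\|e_\la\|_{L^2(M)},\qquad m\ge2,\quad \e>0.
\end{equation}
Inequality \eqref{1.2} was proved in \cite{BR} for $n=2,3$ when $\Sigma$ has nonvanishing curvature, and by Demeter~\cite{De} for a paraboloid when $n=4$. Both inequalities were proved in \cite{HZ} for totally geodesic submanifolds with rational directions. For an arbitrary hyperplane, the divisor bound gives \eqref{1.2} with a loss of $\la^\e$ if $n=2$. In higher dimensions the smallest known losses were $\la^{1/12+\e}$ for $n=3$ (\cite{HZ}) and $\la^{1/8+\e}$ for $n\ge4$ (Zhang and Zhu~\cite{ZZ}).

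From now on $M$ is flat, and we regard functions on $M$ as functions on its universal cover $\R^n$. Let $\varPi_d(r)$ be the set of all $d$-dimensional flat discs of radius $r$ in $\R^n$, each with its Lebesgue measure, and put $\varPi_d=\varPi_d(1)$. Our first result says that \eqref{1.2} holds for all hyperplanes with only a logarithmic loss.

\begin{theorem}\label{theorem1}
Let $M$ be a compact flat manifold of dimension $n\ge2$. There is a constant $C=C(M)$ such that
\begin{equation}\label{1.4}
\sup_{\Sigma\in\varPi_{n-1}}\|e_\la\|_{L^2(\Sigma)}\le C\Bigl(\frac{\log\la}{\log\log\la}\Bigr)^{\frac{n-1}2}\|e_\la\|_{L^2(M)}.
\end{equation}
More generally, if $r\ge1$ and $\Sigma\in\varPi_{n-1}(r)$, then
\begin{equation}\label{1.5}
\frac1{|\Sigma|}\int_\Sigma|e_\la|^2\le C\Bigl(1+\frac{\log\la}{\log(r\log\la)}\Bigr)^{n-1}\|e_\la\|^2_{L^2(M)}.
\end{equation}
\end{theorem}

In particular, there is no loss at all for averages over discs of radius $\la^\e$. Removing the logarithm from \eqref{1.4} is open even for $n=2$. There it amounts to the question of whether an arc of length $\la^{1/2}$ on the circle $|x|=\la$ carries a bounded number of lattice points (see \cite{BR}).

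Our second result deals with codimension four or more. It applies to $L^p$-norms, and to spectral windows of width $\la^{-1}$ as well as to eigenfunctions.

\begin{theorem}\label{theorem2}
Let $M$ be a compact flat manifold of dimension $n$. Let $1\le d\le n$ and $2\le p\le\infty$, and suppose that $\frac n2-\frac dp>2$. If $f$ is a linear combination of eigenfunctions with frequencies in $[\la,\la+\la^{-1}]$, then
\begin{equation}\label{1.6}
\sup_{\Sigma\in\varPi_d}\|f\|_{L^p(\Sigma)}\le C\la^{\frac n2-1-\frac dp}\|f\|_{L^2(M)},\qquad C=C(M,p).
\end{equation}
If $\frac n2-\frac dp=2$, the same holds with $C$ replaced by $C_\e\la^\e$ for every $\e>0$. In particular,
\begin{equation}\label{1.7}
\sup_{\Sigma\in\varPi_{n-m}}\|e_\la\|_{L^2(\Sigma)}\le\|e_\la\|_{L^2(M)}\times
\begin{cases}
C_\e\la^{1+\e},& m=4,\\
C\la^{\frac m2-1},& m\ge5.
\end{cases}
\end{equation}
\end{theorem}

Thus \eqref{1.3} holds for every totally geodesic submanifold of codimension $m\ge4$. Zhang and Zhu~\cite{ZZ} proved \eqref{1.3} for $n\ge5$ and $m\ge\frac{n+3}2$, in which range they also allow curved submanifolds. For smaller $m\ge 4$ their totally geodesic bounds exceed \eqref{1.3} by at least $\la^{1/4}$. When $d=n$ and $M$ is the square torus, \eqref{1.6} is a theorem of Pezzi~\cite{Pe}. When $p=\infty$ it follows from G\"otze's theorem~\cite{Go} on lattice points in ellipsoids.

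On a torus, \eqref{1.6} is optimal for every $\Sigma$. Indeed, by pigeonholing there are arbitrarily large $\la$ for which the window contains at least $c\la^{n-2}$ frequency vectors $k$, and on the square torus these can be taken to have the same length. The function $f(x)=\sum e^{ik\cdot(x-x_0)}$, with $x_0$ the center of $\Sigma$, then saturates \eqref{1.6} on the set $|x-x_0|\le c\la^{-1}$. Some loss is necessary when $m=4$, because the number of representations of an integer $N$ as a sum of four squares is not $O(N)$.

In the two remaining codimensions we do not reach \eqref{1.3}, but we have the following.

\begin{theorem}\label{theorem3}
Let $M$ be a compact flat manifold of dimension $n>m$, where $m=2$ or $3$. Then
\begin{equation}\label{1.8}
\sup_{\Sigma\in\varPi_{n-m}}\|e_\la\|_{L^2(\Sigma)}\le C\la^{\frac m2-\frac34}(\log\la)^{\frac{n-1}2}\|e_\la\|_{L^2(M)}.
\end{equation}
In particular, if $n=3$, every geodesic $\gamma$ of unit length satisfies
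\begin{equation}\label{1.9}
\|e_\la\|_{L^2(\gamma)}\le C\la^{\frac14}\log\la\,\|e_\la\|_{L^2(M)}.
\end{equation}
\end{theorem}

The setting of \eqref{1.9} is the flat case of \cite[Theorem 1.3]{CS}. On the square torus the best earlier exponent was $\frac13$ (\cite{HZ}). As observed in \cite{ZZ}, this is also the exponent that the discrete restriction conjecture would give. For $n\ge4$ the exponents in \cite{ZZ} are $\frac38$ when $m=2$, and they range from $\frac34$ to $\frac{13}{16}$ when $m=3$.

Theorems~\ref{theorem1} and \ref{theorem3} rest on the fact that a sphere has very few lattice points near any line (Lemma~\ref{lemma2.2}). In the plane, results of this kind are due to Cilleruelo and C\'ordoba~\cite{CC} and to Bourgain and Rudnick~\cite[Lemma 2.1]{BR2}. We use an interpolation determinant, in the spirit of Bombieri and Pila~\cite{BP}. The main observation is that, modulo polynomials of lower degree, the equation of the sphere turns the square of the long variable into a small quantity, and that terms of lower degree do not affect the determinant.

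For Theorem~\ref{theorem2} we use the circle method. As in the work of G\"otze~\cite{Go} and of Buterus, G\"otze, Hille and Margulis~\cite{BGHM}, theta sums are controlled by counting points in a family of lattices in $\R^{2n}$. Here the family is an orbit of a copy of $SL_2(\R)$ which acts only in the $m$ directions normal to $\Sigma$. The representations that arise have highest weight at most $m$, and this is why the threshold in \eqref{1.7} does not depend on $n$. We average over the orbit by the method of Eskin, Margulis and Mozes~\cite{EMM}, and we remove the resulting $\la^\e$ with a gap principle modeled on that of Bentkus and G\"otze~\cite{BG}.

\section{Proof of the restriction estimate for hyperplanes}

By Bieberbach's theorem $M$ is finitely covered by a flat torus. So, in proving all three theorems, we may assume that $M=\R^n/\Gamma$ for a lattice $\Gamma$. Let
$$\LL=\{k\in\R^n:\ k\cdot\alpha\in2\pi\Z\ \text{ for all }\alpha\in\Gamma\}.$$
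Then $e_\la=\sum c_ke^{ik\cdot x}$, where the sum is over $k\in\LL$ with $|k|=\la$, and $\|e_\la\|_{L^2(M)}^2=|M|\sum|c_k|^2$.

Throughout, $U$ is the $d$-dimensional subspace parallel to $\Sigma$, and $V=U^\perp$ has dimension $m=n-d$. We write $x_U$ and $x_V$ for the orthogonal projections of $x$. Constants, including those implicit in $\lesssim$ and $\approx$, may depend on $\Gamma$ and on exponents such as $p$ and $\e$. They never depend on $V$ or $\la$. Since $\LL$ is a separated set, comparing volumes gives
\begin{equation}\label{2.1}
\#\{k\in\LL:\ |k_V-v|\le\mu,\ |k_U-\xi|\le2\}\lesssim(1+\mu)^m,\qquad v\in V,\ \xi\in U.
\end{equation}

We start with a known reduction to counting lattice points (see \cite{HZ} and \cite[\S2]{ZZ}). Set
$$A(V,\la,w)=\sup_{\xi\in U}\#\{k\in\LL:\ |k|=\la,\ |k_U-\xi|\le w\}.$$

\begin{lemma}\label{lemma2.1}
If $\Sigma\in\varPi_d(r)$ is parallel to $U$, then
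$$r^{-d}\int_\Sigma|e_\la|^2\lesssim A(V,\la,r^{-1})\,\|e_\la\|_{L^2(M)}^2.$$
\end{lemma}

\begin{proof}
Fix a radial Schwartz function $\psi\ge0$ on $U\simeq\R^d$ with $\psi\ge1$ on the unit ball and $\hat\psi$ supported in the unit ball. If $x_0$ is the center of $\Sigma$, the left side is at most
$$r^{-d}\int_U\psi(y/r)\,|e_\la(x_0+y)|^2\,dy\le\sum_{k,l}|c_k|\,|c_l|\,\bigl|\hat\psi\bigl(r(l-k)_U\bigr)\bigr|.$$
For each $k$ at most $A(V,\la,r^{-1})$ values of $l$ contribute, and vice versa. Now use $2|c_k||c_l|\le|c_k|^2+|c_l|^2$.
\end{proof}

Theorem~\ref{theorem1} therefore follows from the next lemma with $w=r^{-1}$.

\begin{lemma}\label{lemma2.2}
Let $\la\ge3$ and $0<w\le1$. The number of $k\in\LL$ with $|k|=\la$ which lie within distance $w$ of a given line in $\R^n$ is at most
\begin{equation}\label{2.2}
C\Bigl(1+\frac{\log\la}{\log(w^{-1}\log\la)}\Bigr)^{n-1},
\end{equation}
where $C$ depends only on $\LL$.
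\end{lemma}

\begin{proof}
Call the set of these points $S$, and let $s=\#S$. We may assume $s\ge1$, and trivially $s\lesssim\la^n$. Write the line as $\xi+\R\omega$, with $|\omega|=1$ and $\xi\perp\omega$, and use the affine coordinates
$$k=\xi+x\omega+y,\qquad x\in\R,\quad y\in\omega^\perp.$$
On $S$ we have $|x|\le\la$, $|y|\le w$ and
\begin{equation}\label{2.3}
x^2+|y|^2=\la^2-|\xi|^2-2\xi\cdot y.
\end{equation}
What matters is that the right side has degree at most one. The size of its coefficients will play no role.

Let $\PP_j$ be the space of restrictions to $S$ of real polynomials of degree at most $j$, with $\PP_{-1}=\{0\}$. For large $j$ it consists of all real functions on $S$. By \eqref{2.3}, $\PP_j$ is spanned by monomials in $(x,y)$ of degree at most $j$ in which $x$ occurs at most to the first power. Hence
\begin{equation}\label{2.4}
\dim\PP_j\le2(j+1)^{n-1}.
\end{equation}

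Let $z_1,\dots,z_n$ be the linear coordinates on $\R^n$ given by a fixed basis of $\LL$. For a multi-index $\beta$ put
$$P_\beta(k)=\prod_{i=1}^n\binom{z_i(k)}{\beta_i}.$$
These polynomials take integer values on $\LL$, and those with $|\beta|\le j$ span the polynomials of degree at most $j$. Proceeding one degree at a time, we choose a set $\BB$ of $s$ multi-indices such that, for every $j$, the $P_\beta$ with $\beta\in\BB$ and $|\beta|\le j$ form a basis of $\PP_j$. Then
\begin{equation}\label{2.5}
\bigl|\det\bigl(P_\beta(k)\bigr)_{k\in S,\,\beta\in\BB}\bigr|\ge1,
\end{equation}
because the determinant is a nonzero integer. Let
$$D=s^{-1}\sum_{\beta\in\BB}|\beta|$$
be the mean degree. At least half of the elements of $\BB$ have $|\beta|\le2D$, so \eqref{2.4} gives
\begin{equation}\label{2.6}
s\le4(2D+1)^{n-1}.
\end{equation}

To bound $D$ we estimate the determinant from above. Let $|\beta|=j\ge1$. As a polynomial in $(x,y)$, $P_\beta$ has the leading homogeneous part
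$$H(x,y)=\frac1{\beta!}\prod_{i=1}^nz_i(x\omega+y)^{\beta_i}.$$
Since $j!\le n^j\beta!$, we have $|H(x,y)|\le C^j(|x|+|y|)^j/j!$, and this holds for complex $x$ as well. Divide $H$ by $x^2+|y|^2$ as a polynomial in $x$:
$$H(x,y)=(x^2+|y|^2)\,G(x,y)+a(y)+x\,b(y).$$
Here $G$, $a$ and $b$ are real homogeneous polynomials of degrees $j-2$, $j$ and $j-1$, with $G=0$ if $j=1$. By \eqref{2.3}, the restriction of the first term to $S$ belongs to $\PP_{j-1}$. So the function $R_\beta=a(y)+xb(y)$ on $S$ satisfies
\begin{equation}\label{2.7}
P_\beta-R_\beta\in\PP_{j-1}.
\end{equation}
Substituting $x=\pm i|y|$ gives $a(y)\pm i|y|b(y)=H(\pm i|y|,y)$. Thus $|a(y)|$ and $|y||b(y)|$ are at most $(2C|y|)^j/j!$. With a new constant $C$, this yields
\begin{equation}\label{2.8}
\max_S|R_\beta|\le\frac\la w\,\frac{(Cw)^j}{j!}.
\end{equation}
If we put $R_0=1$, then \eqref{2.7} and \eqref{2.8} also hold for $j=0$.

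Order $\BB$ by degree. By \eqref{2.7} and the choice of $\BB$, the matrix $(R_\beta(k))$ is the product of $(P_\beta(k))$ and a triangular matrix with ones on the diagonal. The two determinants are therefore equal. By \eqref{2.5}, \eqref{2.8} and Hadamard's inequality,
$$1\le\Bigl(\frac{s^{1/2}\la}w\Bigr)^s\prod_{\beta\in\BB}\frac{(Cw)^{|\beta|}}{|\beta|!}.$$
Since $j!\ge(j/e)^j$ and $j\log j$ is convex, $\prod_{\beta\in\BB}|\beta|!\ge(D/e)^{Ds}$. Taking $s$-th roots, we get
\begin{equation}\label{2.9}
\Bigl(\frac D{eCw}\Bigr)^D\le\frac{s^{1/2}\la}w.
\end{equation}

If $D\le\max(2,(eC)^2)$, then \eqref{2.2} follows from \eqref{2.6}. Otherwise \eqref{2.9} implies $(D/w)^{D/2}\le s^{1/2}\la$, and so
$$D\log(D/w)\lesssim\log\la.$$
We claim that then $D\lesssim\log\la/\log(w^{-1}\log\la)$. If $D\ge(\log\la)^{1/2}$ or $w^{-1}\ge\log\la$, this holds because $\log(D/w)\ge\frac12\log(w^{-1}\log\la)$. In the remaining case $D<(\log\la)^{1/2}$ and $\log(w^{-1}\log\la)\le2\log\log\la\lesssim(\log\la)^{1/2}$, so it holds again. The claim and \eqref{2.6} give \eqref{2.2}.
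\end{proof}

This finishes the proof of Theorem~\ref{theorem1}.

\section{Proof of the sharp estimates in codimension four or more}

We shall deduce Theorem~\ref{theorem2} from a moment estimate for theta sums over the neighborhood of a subspace. For an orthogonal splitting $\R^n=V\oplus U$ define
\begin{equation}\label{3.1}
\Theta_V(t)=\sup_{x\in\R^n,\ \xi\in U}\Bigl|\sum_{k\in\LL}e^{-\la^{-2}|k_V|^2-|k_U-\xi|^2}\,e^{it|k|^2/2+ik\cdot x}\Bigr|.
\end{equation}

\begin{proposition}\label{prop3.1}
Let $\dim V=m$, where $1\le m\le n$. If $\sigma>2$, then
\begin{equation}\label{3.2}
\int_{-1}^1\Theta_V(t)^{2\sigma/m}\,dt\lesssim\la^{2\sigma-2}.
\end{equation}
If $\sigma=2$, the same holds with an additional factor $\la^\e$ for every $\e>0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theorem2}, assuming Proposition~\ref{prop3.1}]
After translating $f$, we may assume that $\Sigma$ is the unit ball of $U$. Let $\chi(y)=e^{-|y|^2/2}$ for $y\in U$, and put
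$$\rho(k)=e^{-|k|^2/\la^2}\int_{-1}^1(1-|t|)\,e^{it(|k|^2-\la^2)/2}\,dt.$$
The integral equals $(\sin u/u)^2$ with $u=(|k|^2-\la^2)/4$. Hence $\rho\ge0$, and $\rho(k)\gtrsim1$ when $|k|\in[\la,\la+\la^{-1}]$. It is therefore enough to bound the operator
$$E:\ (c_k)\mapsto\chi(y)\sum_{k\in\LL}\rho(k)^{1/2}c_ke^{ik\cdot y}$$
from $\ell^2(\LL)$ to $L^p(U)$. We have
\begin{equation}\label{3.3}
EE^*=\int_{-1}^1(1-|t|)\,e^{-it\la^2/2}\,T_t\,dt,
\end{equation}
where $T_t$ has the kernel
$$\chi(y)\chi(y')\sum_{k\in\LL}e^{-|k|^2/\la^2}e^{it|k|^2/2}e^{ik\cdot(y-y')},\qquad y,y'\in U.$$
This kernel is bounded by $\Theta_{\R^n}(t)$, so $\|T_t\|_{L^1\to L^\infty}\le\Theta_{\R^n}(t)$.

After conjugation by the Fourier transform on $U$, the kernel of $T_t$ becomes a constant times
$$e^{-|\eta-\eta'|^2/4}\sum_{k\in\LL}e^{-|k|^2/\la^2}\,e^{-|k_U-(\eta+\eta')/2|^2}\,e^{it|k|^2/2},\qquad\eta,\eta'\in U.$$
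The factor $e^{-|k_U|^2/\la^2}$ is an average of the characters $e^{ik\cdot x}$, $x\in U$, against a probability measure. So the last sum is bounded by $\Theta_V(t)$, and Schur's test gives $\|T_t\|_{L^2\to L^2}\lesssim\Theta_V(t)$. By interpolation and \eqref{3.3},
$$\|E\|^2_{\ell^2\to L^p}\lesssim\int_{-1}^1\Theta_V(t)^{\frac2p}\,\Theta_{\R^n}(t)^{1-\frac2p}\,dt.$$

Let $\sigma=\frac n2-\frac dp=\frac mp+n(\frac12-\frac1p)$ and $\theta=\frac m{p\sigma}\in[0,1]$. If $m\ge1$, the integrand equals
$$\bigl(\Theta_V^{2\sigma/m}\bigr)^\theta\,\bigl(\Theta_{\R^n}^{2\sigma/n}\bigr)^{1-\theta}.$$
If $m=0$, then $\Theta_V\lesssim1$ and the integrand is $\lesssim\Theta_{\R^n}^{2\sigma/n}$. In either case H\"older's inequality and \eqref{3.2} give $\|E\|^2\lesssim\la^{2\sigma-2}$, with an extra $\la^\e$ if $\sigma=2$. This is the assertion of the theorem.
\end{proof}

The rest of the section is devoted to Proposition~\ref{prop3.1}. For a lattice $\Lambda\subset\R^{2n}$, let $N(\Lambda)\ge1$ be the number of its points in the closed unit ball. Taking differences shows that any ball of radius $\frac12$ contains at most $N(\Lambda)$ points of $\Lambda$. Hence, for fixed $c>0$,
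\begin{equation}\label{3.4}
\sum_{v\in\Lambda}e^{-c|v|^2}\lesssim N(\Lambda),
\end{equation}
uniformly in $\Lambda$.

Let $SL_2(\R)$ act on $(x,y)\in\R^n\times\R^n$ by its standard action on the pair $(x_V,y_V)$, leaving $x_U$ and $y_U$ fixed. We shall use the elements
$$g_{R,t}(x,y)=\bigl(R^{-1}x_V+x_U,\ R(y_V+tx_V)+y_U\bigr),\qquad R\ge1,\ t\in\R,$$
which satisfy
\begin{equation}\label{3.5}
g_{T,s}\,g_{R,t}=g_{TR,\,t+s/R^2}.
\end{equation}
Let $\Lambda_0=\LL\times\Gamma$, and for $\mu\ge1$ define $Q(\mu,t)$ by
\begin{equation}\label{3.6}
N(g_{\mu,t}\Lambda_0)=\bigl(\mu/Q(\mu,t)\bigr)^m.
\end{equation}
This quantity takes the place of the denominator of $t$ in the classical circle method. The pairs $(h,\alpha)\in\LL\times\Gamma$ counted in \eqref{3.6} satisfy
\begin{equation}\label{3.7}
|h_V|\le\mu,\qquad|h_U|\le1,\qquad|\alpha_V+th_V|\le\mu^{-1},\qquad|\alpha_U|\le1.
\end{equation}
By \eqref{2.1} there are $O(\mu^m)$ choices of $h$, and each allows $O(1)$ choices of $\alpha$. Therefore
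\begin{equation}\label{3.8}
1\lesssim Q(\mu,t)\le\mu.
\end{equation}

\begin{lemma}\label{lemma3.2}
For $|t|\le1$ we have $\Theta_V(t)^{2/m}\lesssim\la^2/Q(\la,t)$.
\end{lemma}

\begin{proof}
Put $q(x)=\la^{-2}|x_V|^2+|x_U|^2$ and $q^*(x)=\la^2|x_V|^2+|x_U|^2$. Multiply the sum in \eqref{3.1} by its conjugate, and call the two summation variables $k+h$ and $k$. Since
$$q(k+h-\xi)+q(k-\xi)=2q(k+h/2-\xi)+q(h)/2,$$
the product is at most
$$\sum_{h\in\LL}e^{-q(h)/2}\Bigl|\sum_{k\in\LL}e^{-2q(k+h/2-\xi)}e^{ith\cdot k}\Bigr|
\lesssim\la^m\sum_{h\in\LL}\sum_{\alpha\in\Gamma}e^{-q(h)/2-q^*(\alpha+th)/8}.$$
Here we applied Poisson summation to the inner sum. For $|t|\le1$ we have $|h_U|^2+|\alpha_U+th_U|^2\gtrsim|h_U|^2+|\alpha_U|^2$, so the last exponent is at most $-c|g_{\la,t}(h,\alpha)|^2$. By \eqref{3.4}, $\Theta_V(t)^2\lesssim\la^mN(g_{\la,t}\Lambda_0)$, which is the claim.
\end{proof}

The next lemma is the main step. Its proof follows the scheme of \cite[\S5]{EMM}. Our action has fixed vectors, so there is no contraction on average, but all we need is that the growth is slow.

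\begin{lemma}\label{lemma3.3}
For every $\e>0$ there is a constant $C=C(n,\e)$ such that, for every lattice $\Lambda\subset\R^{2n}$ and every $R\ge1$,
\begin{equation}\label{3.9}
\int_{-1}^1N(g_{R,t}\Lambda)^{2/m}\,dt\le CR^\e N(\Lambda)^{2/m}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that every nonzero $\zeta$ in the exterior algebra of $\R^{2n}$ satisfies
\begin{equation}\label{3.10}
\int_{-1}^1|g_{T,t}\zeta|^{-2/m}\,dt\le C_n|\zeta|^{-2/m},\qquad T\ge1.
\end{equation}
In the standard representation on $\R^2$, a unit vector $v=(x,y)$ has
$$|g_{T,t}v|^2=T^{-2}x^2+T^2(y+tx)^2.$$
If $|x|\ge\frac13$, the integral of the reciprocal over $\R$ is $\pi/x^2\le9\pi$. If $|x|<\frac13$, then $|y+tx|\ge\frac13$ for $|t|\le1$. So
\begin{equation}\label{3.11}
\int_{-1}^1|g_{T,t}v|^{-2}\,dt\le C|v|^{-2}.
\end{equation}
By considering real and imaginary parts, this extends to nonzero $v\in{\mathbb C}^2$.

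Next, every nonzero element of the symmetric power $\mathrm{Sym}^j(\R^2)$, $j\ge1$, factors over ${\mathbb C}$ as $v_1\cdots v_j$ with $v_i\in{\mathbb C}^2$. By homogeneity and compactness, the norm of any such product is comparable to $\prod|v_i|$. Thus \eqref{3.11} and H\"older's inequality give \eqref{3.10} in $\mathrm{Sym}^j(\R^2)$ for $1\le j\le m$. For $j=0$ it is trivial.

Now the exterior algebra is a direct sum of representations $\mathrm{Sym}^j(\R^2)$. Only $j\le m$ can occur, since the largest eigenvalue of $g_{T,0}$ on it is $T^m$. Keeping only the largest component of $\zeta$, we obtain \eqref{3.10}. The constant is independent of $V$, because the actions for different $V$ of the same dimension are conjugate by orthogonal maps.

We turn to lattices. Call a subspace $W\subset\R^{2n}$ rational if it is spanned by $W\cap\Lambda$. Let $\delta(W)$ be the covolume of $W\cap\Lambda$ in $W$, with $\delta(\{0\})=1$. This is the norm of the exterior product of a basis of $W\cap\Lambda$. We use two standard facts from the geometry of numbers:
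\begin{equation}\label{3.12}
N(\Lambda)\approx\max_W\delta(W)^{-1},\qquad\delta(W\cap W')\,\delta(W+W')\le\delta(W)\,\delta(W').
\end{equation}
In the first, the constants depend only on $n$. It holds because, by Minkowski's second theorem, both sides are comparable to $\prod_i\max(1,s_i^{-1})$, where the $s_i$ are the successive minima of $\Lambda$ (see \cite[Chapter VIII]{Ca}). The second is \cite[Lemma 5.6]{EMM}.

Fix $T\ge1$ and let $B=(2T)^{2n}$. For $|t|\le1$ the map $g_{T,t}$ changes every covolume by a factor between $B^{-1}$ and $B$. Define
$$\phi(W)=B^{-3i(2n-i)}\,\delta(W)^{-1},\quad i=\dim W,\qquad\text{and}\qquad F(\Lambda)=\max_W\phi(W).$$
Say that $W$ is relevant if $\phi(W)\ge B^{-2}F(\Lambda)$. For $|t|\le1$ we have $F(g_{T,t}\Lambda)\ge B^{-1}F(\Lambda)$, so the maximum defining $F(g_{T,t}\Lambda)$ is attained at the image of a relevant subspace.

There is at most one relevant subspace of each dimension. Indeed, suppose that $W\ne W'$ are relevant and have dimension $i$. Their intersection and sum have dimensions $i-j$ and $i+j$ for some $j\ge1$, and \eqref{3.12} gives the contradiction
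$$F(\Lambda)^2\ge\phi(W\cap W')\,\phi(W+W')\ge B^{6j^2}\phi(W)\phi(W')\ge B^2F(\Lambda)^2.$$
Applying \eqref{3.10} to the at most $2n+1$ relevant subspaces, we conclude that every lattice satisfies
\begin{equation}\label{3.13}
\int_{-1}^1F(g_{T,t}\Lambda)^{2/m}\,dt\le C_0F(\Lambda)^{2/m},
\end{equation}
where $C_0$ depends only on $n$.

To iterate this, note that for $\Phi\ge0$ and $0<\kappa\le1$,
$$\int_{-1}^1\Phi(t)\,dt\le\int_{-1}^1\int_{-1}^1\Phi(t+\kappa s)\,ds\,dt.$$
Together with \eqref{3.5} and \eqref{3.13}, this shows by induction on $J$ that
$$\int_{-1}^1F(g_{T^J,t}\Lambda)^{2/m}\,dt\le C_0^JF(\Lambda)^{2/m}.$$
By \eqref{3.12}, $B^{-3n^2}N\lesssim F\lesssim N$. Taking $T=R^{1/J}$, we find that the left side of \eqref{3.9} is
$$\lesssim C_0^J\,(2R^{1/J})^{12n^3}N(\Lambda)^{2/m}.$$
It remains to fix an integer $J\ge12n^3/\e$.
\end{proof}

Apply the lemma with $\Lambda=g_{\mu,t_0}\Lambda_0$ and $R=\la/\mu$. In view of \eqref{3.5} and \eqref{3.6}, the result is
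\begin{equation}\label{3.14}
\int_{|t-t_0|\le\mu^{-2}}Q(\la,t)^{-2}\,dt\lesssim(\la/\mu)^\e\,\la^{-2}\,Q(\mu,t_0)^{-2},\qquad1\le\mu\le\la.
\end{equation}
Taking $\mu=1$ and $t_0=0$, and using Lemma~\ref{lemma3.2}, we already obtain the case $\sigma=2$ of Proposition~\ref{prop3.1}. To avoid a loss when $\sigma>2$ we need the following gap principle. For $V=\R^n$ it is a form of the multiplicative inequality of Bentkus and G\"otze~\cite{BG}.

\begin{lemma}\label{lemma3.4}
There is a constant $C_1\ge1$ with the following property. If $\mu,K\ge1$, $|t|,|t'|\le1$, and both $Q(\mu,t)$ and $Q(\mu,t')$ are at most $K$, then
$$|t-t'|\le C_1K^2\mu^{-2}\qquad\text{or}\qquad|t-t'|\ge(C_1K^2)^{-1}.$$
\end{lemma}

\begin{proof}
We may assume that $\tau=|t-t'|>0$. Let $X$ be the set of $h\in\LL$ for which \eqref{3.7} holds with some $\alpha\in\Gamma$, and define $X'$ likewise with $t'$. Both sets have $\gtrsim(\mu/K)^m$ elements. By \eqref{2.1}, $X-X'$ has $O(\mu^m)$ elements. So there is a $z\in\LL$ with
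$$\#\bigl(X\cap(z+X')\bigr)\gtrsim\mu^mK^{-2m}.$$

Let $\nu=\min(\mu,2/\tau)\ge1$. The ball of radius $\mu$ in $V$ is covered by $O((\mu/\nu)^m)$ sets of diameter $\nu$. One of them contains the $V$-components of $\gtrsim\nu^mK^{-2m}$ points of $X\cap(z+X')$. Subtracting one of these points from all of them, we get a set $Y\subset\LL$ with $\#Y\gtrsim\nu^mK^{-2m}$. Each $h\in Y$ lies in both $X-X$ and $X'-X'$, and it satisfies $|h_V|\le\nu$ and $|h_U|\le2$. Combining the four corresponding instances of \eqref{3.7}, we find $\alpha\in\Gamma$ with
$$|\alpha_V+(t-t')h_V|\le4\mu^{-1},\qquad|\alpha_U|\le4.$$

Since $\tau\nu\le2$, we have $|\alpha|\le10$, so there are only $O(1)$ possibilities for $\alpha$. Each confines $h_V$ to a ball of radius $4/(\mu\tau)$. By \eqref{2.1}, $\#Y\lesssim(1+(\mu\tau)^{-1})^m$. Comparing the two bounds for $\#Y$ gives
$$\nu\lesssim K^2\bigl(1+(\mu\tau)^{-1}\bigr).$$
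This is the first alternative if $\tau\le2/\mu$, and the second otherwise.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop3.1}]
For $K\ge1$ let
$$\Omega_K=\{t\in[-1,1]:\ Q(\la,t)\le K\}.$$
We claim that for every $\e>0$
\begin{equation}\label{3.15}
|\Omega_K|\lesssim K^{2+\e}\la^{-2}.
\end{equation}
If $C_1^3K^6\ge\la^2$, then $\la\lesssim K^3$, and this follows from Chebyshev's inequality and \eqref{3.14} with $\mu=1$.

Suppose then that $C_1^3K^6<\la^2$, and let $\mu=\la/(C_1^{1/2}K)\in[1,\la]$. Choose a maximal set of points $t_i\in\Omega_K$ whose mutual distances exceed $\mu^{-2}=C_1K^2\la^{-2}$. Lemma~\ref{lemma3.4}, applied at scale $\la$, shows that
\begin{equation}\label{3.16}
|t_i-t_j|\ge(C_1K^2)^{-1}>C_1K^2\mu^{-2},\qquad i\ne j.
\end{equation}
In particular there are $O(K^2)$ of these points.

Now let $1\le K'\le K$, and apply Lemma~\ref{lemma3.4} at scale $\mu$ to those $t_i$ with $Q(\mu,t_i)\le K'$. The first alternative is excluded by \eqref{3.16}, so there are $O(K'^2)$ such points. Summing over dyadic $K'$ and using \eqref{3.8}, we get
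$$\sum_iQ(\mu,t_i)^{-2}\lesssim\log(2K).$$
The intervals $|t-t_i|\le\mu^{-2}$ cover $\Omega_K$, and $\la/\mu\approx K$. So \eqref{3.14} gives
$$K^{-2}|\Omega_K|\lesssim K^{\e/2}\,\la^{-2}\log(2K),$$
which proves \eqref{3.15}.

Finally, let $\sigma>2$ and take $\e<\sigma-2$. By Lemma~\ref{lemma3.2}, \eqref{3.8} and \eqref{3.15},
$$\int_{-1}^1\Theta_V(t)^{2\sigma/m}\,dt\lesssim\la^{2\sigma}\sum_{j\ge0}2^{-j\sigma}|\Omega_{2^j}|\lesssim\la^{2\sigma-2}.$$
This proves \eqref{3.2}, and with it Theorem~\ref{theorem2}.
\end{proof}

\section{Further improvements in codimensions two and three}

In the remaining codimensions we cover the relevant part of the sphere by unit tubes and apply Lemma~\ref{lemma2.2} to each one. The covering is a variant of one used in \cite[\S3]{ZZ}.

\begin{lemma}\label{lemma4.1}
Let $\dim V=m\ge2$ and $\xi\in U$. The set
$$Z=\{x\in\R^n:\ |x|=\la,\ |x_U-\xi|\le1\}$$
is covered by the unit neighborhoods of $O(\la^{m-\frac32})$ lines.
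\end{lemma}

\begin{proof}
It suffices to cover the projection of $Z$ onto $V$ by this many unit tubes in $V$. Indeed, $Z$ is then covered by as many tubes of radius $2$, and each of these is covered by $O(1)$ unit tubes.

We may assume that $Z$ contains a point $x^0$. Let $r=|x^0_V|\le\la$. Every $x\in Z$ satisfies
$$\bigl||x_V|^2-r^2\bigr|=\bigl||x_U|^2-|x^0_U|^2\bigr|\le4\la.$$
If $r\le4\la^{1/2}$, the projection lies in a ball of radius $O(\la^{1/2})$. This is covered by $O(\la^{\frac{m-1}2})$ parallel unit tubes, and $\frac{m-1}2\le m-\frac32$.

If $r>4\la^{1/2}$, the projection lies in the shell $||x_V|-r|\le4\la/r$. Cut the shell into $O((r\la^{-1/2})^{m-1})$ sectors of angular diameter $\la^{1/2}/r$. Each sector lies in a box with $m-1$ sides of length $O(\la^{1/2})$ and one side of length $O(\la/r)$. Since $\la/r\ge1$, such a box is covered by $O(\la^{\frac{m-2}2}\la/r)$ unit tubes parallel to one of its long sides. The total number of tubes is $O(r^{m-2}\la^{1/2})=O(\la^{m-\frac32})$.
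\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem3}]
By Lemma~\ref{lemma4.1}, and Lemma~\ref{lemma2.2} with $w=1$,
$$A(V,\la,1)\lesssim\la^{m-\frac32}(\log\la)^{n-1}.$$
Lemma~\ref{lemma2.1} now gives \eqref{1.8}, and \eqref{1.9} is the case $n=3$, $m=2$.
\end{proof}

\noindent{\bf Remark.}
The conjectured bound \eqref{1.3} remains open for $m=2,3$, where \eqref{1.8} misses it by a factor of about $\la^{1/4}$. Already for $n=3$ and $m=2$ it would imply that a cap of radius $\la^{1/2}$ on the sphere $|x|=\la$ contains $O(\la^\e)$ integer points, which is an unsolved conjecture from \cite[\S2]{BR}. Our arguments also use the flatness of $\Sigma$ in an essential way, since it is what makes frequencies with different projections to $U$ almost orthogonal on $\Sigma$. They do not prove \eqref{1.2} or \eqref{1.3} for curved submanifolds.

\end{document}
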